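\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\e{\varepsilon}
\def\cP{{\mathcal P}}
\def\cN{{\mathcal N}}
\def\cM{{\mathcal M}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\jac}{Jac}

\begin{document}
\title[Hyperbolic H\'enon maps without sinks]{Hyperbolic H\'enon Maps without Sinks\\ Need Not Have Cantor Julia Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Fatou and Julia, a hyperbolic polynomial with no attracting cycle in $\CC$ has a Cantor Julia set. Dujardin conjectured the same for dissipative hyperbolic polynomial automorphisms of $\CC^2$. We disprove this conjecture. For every sufficiently small positive Jacobian we construct a composition of two H\'enon maps which is uniformly hyperbolic, has no attracting cycle, and has a nondegenerate continuum in its Julia set. The mechanism is a figure eight whose double point lies at a fold, and whose two strands are told apart by their pasts.
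\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the relation between the attracting cycles of a hyperbolic holomorphic map and the topology of its Julia set. For polynomials in one variable the relation is classical. If a hyperbolic polynomial has no attracting cycle in $\CC$, then all its critical points escape and its Julia set is a Cantor set. Our aim is to decide whether this remains true in two variables.

Let $f$ be a composition of H\'enon maps $(x,y)\mapsto(y,p(y)+ax)$ with $\deg p\geq2$ and $a\neq0$. Let $K^+$ and $K^-$ be the sets of points with bounded forward and backward orbits. Put $K=K^+\cap K^-$ and $J=\partial K^+\cap\partial K^-$. The map $f$ is {\it hyperbolic} if its Julia set $J$ is a hyperbolic set, and {\it dissipative} if $|\jac f|<1$. Dujardin~\cite{D} conjectured that {\it if $f$ is dissipative and hyperbolic and has no attracting periodic point, then $J$ is a Cantor set}. The conjecture is restated by Dujardin and Lyubich~\cite[Conjecture 1.2]{DL} as a motivating question for their structure theory of hyperbolic maps. We show that it is false.

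\begin{thm}
\label{thm:main}
For every sufficiently small $a>0$ there are a polynomial $P$, a number $\tau\in\CC$ and numbers $b,\beta>0$ such that the automorphism $f(x,u)=(x',u')$ given by
\begin{equation}
\label{eq:f}
x'=P(u)+bx,\qquad u'=(x')^2+\beta u+\tau
\end{equation}
has Jacobian $b\beta=a$, is hyperbolic, has no attracting periodic point, and has a nondegenerate continuum in its Julia set.
\end{thm}

The two halves of the construction are stated precisely in Section~\ref{sec:def}.

Earlier results pointed the other way. Hubbard and Oberste-Vorth~\cite{HO} identified the Julia set of a small perturbation of an expanding polynomial with an inverse limit, so the conjecture holds for these maps. Bedford and Smillie~\cite{BS2} described connected hyperbolic Julia sets as quotients of a solenoid, and Dujardin~\cite{D} proved that a dissipative hyperbolic map with connected Julia set has an attracting cycle. The closest work is~\cite{DL}, where the conjecture is proved under two extra hypotheses: that $|\jac f|<1/\deg f$, and that stable holonomies can be continued along paths in the unstable slices of $J$. In our examples the degree is chosen after the Jacobian and is very large. We do not decide the conjecture in the range $|\jac f|<1/\deg f$, nor for quadratic H\'enon maps.

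Ishii and Smillie~\cite{IS} showed that a map which is hyperbolic with respect to product cone fields is modeled by the expanding system obtained by freezing the contracting coordinate. The value at which it is frozen does not matter. Our examples rest on the failure of this principle at a fold, and no expanding polynomial models them.

\begin{cor}
\label{cor:open}
There is a nonempty open set of compositions of two H\'enon maps which are dissipative and hyperbolic, have only saddle periodic points, and for which $f:J\to J$ is topologically conjugate neither to a subshift nor to the inverse limit of an expanding polynomial on its Julia set.
\end{cor}

Hyperbolic H\'enon maps without a polynomial model were constructed by Ishii~\cite{I}, by a ``fusion'' of two polynomials acting at different heights. The idea that the one-dimensional map seen by an orbit may depend on its past comes from there.

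Here is the mechanism. Take a figure eight in the $x$-plane which is symmetric under $x\mapsto-x$. Squaring folds it onto a loop with a corner at $0$. We cut the loop open at the corner and thicken it to a disk $\Omega$. The map $P$ lays $\Omega$ back and forth over the figure eight, and sends the inside of the loop towards infinity, so that no sink appears. If the critical value of the fold were in the cut, the preimage of $\Omega$ would fall into two pieces. But the critical value $\beta u+\tau$ depends on the previous point $u$ of the orbit. Orbits which reach the double point along one strand come from near a finite set $Y^+$, and those on the other strand from near a different finite set $Y^-$. We thread one end of $\Omega$ through $\beta Y^+$ and the other through $\beta Y^-$. Each strand then finds the critical value in its own end of $\Omega$, and passes through the fold unbroken. No single past serves both strands, so the maximum principle does not fill the lobes.

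It remains to make $P$ a polynomial without losing hyperbolicity. We control its critical values by adding a high power of a lemniscate polynomial; see~\cite{BL} for general approximation theorems of this kind, obtained differently. This creates many new pasts, and hence many new critical values of the fold. We make the dangerous ones almost pointlike by means of a peak function, and then remove all tangencies by a parameter exclusion in the spirit of Palis and Takens~\cite{PT}.

Sections~\ref{sec:def} and~\ref{sec:cross} suffice for the existence of the continuum. Hyperbolicity is proved in Sections~\ref{sec:seg}, \ref{sec:poly}, \ref{sec:excl} and~\ref{sec:hyp}, independently of Section~\ref{sec:cross}.

\section{Figure-eight systems: Definitions and results}
\label{sec:def}

Fix an integer $k$ so large that $\lambda=k/2000$ satisfies $2k\leq\lambda^{1.01}$. For small $\e>0$ put
$$\kappa=10/k,\qquad b=\e^4,\qquad\beta=\e^{100}.$$
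In Sections~\ref{sec:def}--\ref{sec:cross} the symbols $O$ and $o$ refer to $\e\to0$ with $k$ fixed, and all statements hold for sufficiently small $\e$. We write $D(z,\rho)$ for an open disk.

\subsection{The figure eight}

For $s>0$ let $E_s$ be the ellipse $\{\cos t:|\im t|<s\e\}$. For fixed $s<s'$ the distance from $E_s$ to $\partial E_{s'}$ is at least a constant times $\e^2$, which is much larger than $b$. Let $\mu$ be the even $2\pi$-periodic function with
$$\mu(a)=\max\{-\e,\min\{\e,\pi/2-a\}\}\qquad(0\leq a\leq\pi).$$
Put
$$H(t)=\im t-\mu(\re t),\qquad A=\{t\in\CC/2\pi\ZZ:|H(t)|\leq\e/4\}.$$
Then $H(\pi-t)=-H(t)$. The set $\cos A\subset E_{3/2}$ is a thickened figure eight. Its lobes surround $\pm1$, and its strands pass through $0$ at $t=\pm\pi/2$.

If $|H(t)|\leq\e/2$, then $|\sin t|\geq\e/2$, and on $D(t,\e/4)$ the cosine is injective and omits $\pm1$. A change of $\cos t$ by $O(b)$ therefore corresponds to a change of $t$ by $O(b/\e)$.

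\subsection{The domain and its two ends}

Let $T_k$ be the Chebyshev polynomial, $T_k(\cos t)=\cos kt$. Put
$$T(z)=T_k\Big(\frac{z-a_0}{l}\Big),\qquad l=\frac{\pi}{2\cos(\pi/4k)},$$
where $a_0>0$ is small and independent of $\e$. For $a_0=0$ we would have $|T(\pm\pi/2)|=\cos(\pi/4)$. So we can choose $a_0$ such that $T$ maps $[-\pi/2,\pi/2]$ into $[-1,1]$, such that $1/2<|T(\pm\pi/2)|<1$, and such that the zeros $a_1,\dots,a_k$ of $T$ have distinct absolute values in $(0,\pi/2)$.

For $\sigma=\pm1$ let $t_{j,\sigma}$ be the solution near $a_j+i\e$ of
\begin{equation}
\label{eq:states}
T(t-i\e)+\sigma b\cos t=0,
\end{equation}
and put
$$y_{j,\sigma}=\cos^2t_{j,\sigma},\qquad Y^\pm=\{y_{j,\sigma}:\pm\sigma T'(a_j)<0\}.$$
We have $y_{j,\sigma}\to\cos^2a_j\in(0,1)$ and
$$y_{j,1}-y_{j,-1}=b\,\big(2\sin(2a_j)\cos(a_j)/T'(a_j)+o(1)\big).$$
Thus the real parts of any two of these $2k$ points differ by at least a constant times $b$, and by much more than their imaginary parts do.

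We next draw disjoint channels through $Y^+$ and $Y^-$. Put $\delta=\e b$ and $d^\pm(a)=\dist(a,\re Y^\pm)$. For $a\geq\min\re Y^\pm-\delta$ let
$$\ell^\pm(a)=\mp\min_{y\in Y^\pm}\big(\mp\im y+\max\{|a-\re y|-\delta,0\}\big),$$
and extend $\ell^\pm$ continuously and affinely to the left so that $\ell^\pm(0)=\mp4$. The graph of $\ell^-$ is a zigzag which starts at $4i$ and comes down to a short horizontal segment through each point of $Y^-$. The graph of $\ell^+$ starts at $-4i$ and comes up to the points of $Y^+$. Define
$$\Gamma^\pm=\big\{z:|z|\leq4,\ \re z<1,\ |\im z-\ell^\pm(\re z)|<\sqrt\e\max\{\delta,d^\pm(\re z)\}\big\}.$$
The spacing of the points gives $\ell^--\ell^+\geq(d^++d^-)/2$ and $\delta=o(d^++d^-)$. Hence $\Gamma^+$ and $\Gamma^-$ have disjoint closures.

The map $\cos^2$ is injective on the half-strip $\{|\re t|<\pi/2,\ \im t>0\}$, which contains
$$\Theta=\{t:|\re t|<\pi/2,\ |H(t)|<\kappa\mu(\re t)\}.$$
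The end of $\cos^2\Theta$ corresponding to $t\to\pm\pi/2$ approaches $0$ in a sector about the direction $\mp i$, of opening comparable to $\kappa$. We cut off both ends and attach the channels:
$$\Omega=\big(\cos^2\Theta\cap\{|u|>4\beta\}\big)\cup\beta\Gamma^+\cup\beta\Gamma^-.$$
This is a Jordan domain contained in $\{0<|u|<2\}$. Let
$$\zeta:\Omega\longrightarrow S=\{z:|\im z|<\kappa\e\}$$
be the conformal map which sends the boundary points $\beta(1+i\ell^\pm(1))$ to $\pm\infty$ and satisfies $\re\zeta(\cos^2(i\e))=0$.

\begin{lmm}
\label{lmm:riemann}
\begin{enumerate}
\item For $t\in\Theta$ with $|\re t|\leq\pi/2-\sqrt\e$, the function $\zeta(\cos^2t)-(t-i\e)$ and its derivative are $O(\beta^2)$. On the two remaining pieces of $\Omega$ we have $\pm\re\zeta>\pi/2-2\sqrt\e$.
\item There are closed intervals $\Delta^\pm$ within $o(1)$ of $\pm\pi/2$ such that
$$B^\pm=\zeta^{-1}\{z:\re z\in\Delta^\pm,\ |\im z|\leq\e^2\}$$
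lies in $\{|u|<4\beta\}$ and contains $D(\beta y,\beta^{6/5})$ for every $y\in Y^\pm$.
\end{enumerate}
\end{lmm}

\begin{proof}
The harmonic function $\im\zeta$ equals $\pm\kappa\e$ on the two arcs of $\partial\Omega$ between the marked points. Suppose that a rectangle is mapped conformally into $\Omega$ with one long side on each arc. In the rectangle, subtract from $\im\zeta$ the affine function with the same values on the long sides. The difference is $O(\e)$ and vanishes on these sides. Its Fourier expansion shows that, at distance $M$ widths from the short sides, $\zeta$ is affine up to a relative $C^1$ error $O(e^{-M})$. This holds up to the long sides. Applying it to $\Theta\cap\{|\re t|<\pi/2-\e\}$, with $M$ comparable to $\e^{-1/2}$, gives (i).

For $y\in Y^\pm$ apply it to the rectangle in $\Gamma^\pm$ with center $y$, half-length $\delta$ and half-width $\sqrt\e\,\delta$. We find that $\zeta$ maps $D(\beta y,\beta^{6/5})$ into the $\e^2$-neighborhood of the real number $\re\zeta(\beta y)$. Also, the vertical segments of $S$ within $\e$ of this number correspond to cross-cuts of the rectangle. Let $\Delta^\pm$ be the smallest closed interval containing the $\e$-neighborhoods of these numbers. Then $B^\pm$ lies beyond a cross-cut of the first rectangle of the channel, and hence in $\{|u|<4\beta\}$.

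It remains to locate $\Delta^\pm$. Join $\cos^2(\pm(\pi/2-\sqrt\e)+i\e)$ to $\beta y$ along the middle of $\cos^2\Theta$ and of the channel. On this path $\int|du|/\dist(u,\partial\Omega)$ is $O(\e^{-1/2})$ over the straight part of $\Theta$, $O(\log(1/\beta))$ over its corner, and $O(\e^{-1/2}\log(1/\delta))$ over the junction and the channel. The hyperbolic distance between the endpoints is thus $O(\e^{-1/2}\log(1/\e))$. Since $S$ has width $2\kappa\e$, their values of $\re\zeta$ differ by $o(1)$.
\end{proof}

Put $\phi=T\circ\zeta$ and $U_s=\phi^{-1}(E_s)$ for $s\leq4$. The ellipse $T^{-1}(E_4)=a_0+lE_{4/k}$ is relatively compact in $S$. So $U_s$ is a Jordan domain, relatively compact in $\Omega$, and $\phi:U_s\to E_s$ is proper of degree $k$ with critical values $\pm1$. By the choice of $T$,
\begin{equation}
\label{eq:B}
u\in B^\pm,\ \phi(u)=\cos t\quad\Longrightarrow\quad\im t=O(\e^2),\ |\mu(\re t)|=\e.
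\end{equation}
In particular $B^\pm\subset U_2$ and $\phi(B^\pm)\cap\cos A=\emptyset$.

\begin{dfn}
Let $\cP$ be the set of pairs $(\tau,P)$ where $|\tau|<\beta^2$ and $P$ is holomorphic on $U_3$ with $\|P-\phi\|<\beta^2$ in the supremum norm on $U_3$. For $(\tau,P)\in\cP$ the map $f=f_{\tau,P}$ defined by \eqref{eq:f} on $\CC\times U_3$ is called a {\it figure-eight system}.
\end{dfn}

The next lemma says that orbits follow the figure eight, and that they reach its double point only from near $Y^+\cup Y^-$.

\begin{lmm}
\label{lmm:gate}
Let $(\tau,P)\in\cP$.
\begin{enumerate}
\item If $u\in\Omega$ and $|x^2-u|\leq3\beta$, then $D(x,3b)\subset\cos A$.
\item If $u\in U_3$, $|x^2-u|\leq\beta^{1/4}$ and $|P(u)+bx|\leq\beta^{1/4}$, then $u=y_{j,\sigma}+O(\beta^{1/4})$. Here $a_j$ is the zero of $T$ nearest to $\zeta(u)$, and $\sigma=\sgn\re x$.
\end{enumerate}
\end{lmm}

\begin{proof}
In (i), $x$ is within $O(\sqrt\beta)$ of $\cos t$ for some $t\in\overline\Theta\cup(\pi-\overline\Theta)$, and there $|H(t)|\leq\kappa\e$. In (ii) we have $\phi(u)=O(b)$, so $\zeta(u)=a_j+O(b)$. By Lemma~\ref{lmm:riemann}(i), $u=\cos^2t$ with $t-i\e=\zeta(u)+O(\beta^2)$. Then $x=\sigma\cos t+O(\beta^{1/4})$, so $t$ solves \eqref{eq:states} up to an error $O(\beta^{1/4})$. Since $T'(a_j)\neq0$, the claim follows.
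\end{proof}

\subsection{Statement of results}

Theorem~\ref{thm:main} will follow from the next two statements.

\begin{thm}
\label{thm:continuum}
For every $(\tau,P)\in\cP$ the parabola $\{u=x^2+\tau\}$ contains a nondegenerate continuum whose forward images under $f_{\tau,P}$ all lie in $\cos A\times U_2$.
\end{thm}

\begin{thm}
\label{thm:completion}
There is $(\tau,P)\in\cP$, with $P$ a polynomial, such that the set $K$ of the automorphism $f_{\tau,P}$ of $\CC^2$ is a hyperbolic set of saddle type.
\end{thm}

The first is proved in Section~\ref{sec:cross}, and the proof of the second is completed in Section~\ref{sec:hyp}.

\section{Orbit segments and their continuation}
\label{sec:seg}

In this section we show that a finite orbit of a figure-eight system is locally determined by its first $x$-coordinate and its last $u$-coordinate. From now on $C$ denotes constants which may depend on $k$ and $\e$, but not on the orbit, its length, or $(\tau,P)$.

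\subsection{The linear estimate}

\begin{dfn}
A {\it segment} of length $m\geq0$ is an orbit $(x_n,u_n)_{0\leq n\leq m}$ of a figure-eight system with $|x_0^2-u_0|<\beta^{1/4}$, $u_n\in U_3$ for $n<m$, and $u_m\in\Omega\setminus(B^+\cup B^-)$.
\end{dfn}

These are open conditions on $(x_0,u_0,\tau,P)$.

\begin{lmm}
\label{lmm:segment}
For a segment and $1\leq n\leq m$, the points $x_n$ and $\phi(u_{n-1})$ lie in $\cos A$, and $|x_n|\geq\beta^{2/3}$.
\end{lmm}

\begin{proof}
We have $|x_n^2-u_n|\leq3\beta$ and $|\phi(u_{n-1})-x_n|<3b$, so Lemma~\ref{lmm:gate}(i) gives the first claim. Hence no $u_n$ lies in $B^\pm$. If $|x_n|<\beta^{2/3}$, then Lemma~\ref{lmm:gate}(ii) gives $u_n=\beta y_{j,\sigma}+O(\beta^{5/4})$. This point lies in $B^+\cup B^-$, a contradiction.
\end{proof}

Dots denote an infinitesimal variation of a segment and of $(\tau,P)$.

\begin{prp}
\label{prp:linear}
Put $w=|\dot\tau|+\|\dot P\|$. For a segment of length $m\geq1$,
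\begin{equation}
\label{eq:linear}
|\dot u_0|\leq|u_0|\big(\e|\dot x_0|+\beta^{-4/5}(\lambda^{-m}|\dot u_m|+w)\big).
\end{equation}
For $m\geq0$ and all $n$ we have $|\dot x_n|+|\dot u_n|\leq C(|\dot x_0|+|\dot u_m|+w)$.
\end{prp}

\begin{proof}
Put $d_n=\dist(u_n,\partial\Omega)\leq|u_n|$. For $n\geq1$ put $\xi_n=|1-x_n^2|^{1/2}\in[\e/2,2]$.

For $n<m$ write $\phi(u_n)=\cos t$ with $t\in A$. The branch of $\phi^{-1}\circ\cos$ sending $t$ to $u_n$ is univalent on $D(t,\e/4)$, with values in $U_3$. Koebe's quarter theorem gives $|\phi'(u_n)|\geq\e|\sin t|/(16d_n)$. Cauchy's estimate on the same disk gives $P'(u_n)/\phi'(u_n)=1+o(1)$. Since $|\sin t|=(1+o(1))\xi_{n+1}$,
\begin{equation}
\label{eq:koebe}
|P'(u_n)|\geq\frac{\e\xi_{n+1}}{20d_n}\geq\frac{\e^2}{80}.
\end{equation}

We claim that $d_n\leq8\kappa\e|x_n|\xi_n$ for $n\geq1$. If $|u_n|\leq10\beta$ this follows from Lemma~\ref{lmm:segment}. Otherwise $u_n=\cos^2t$ with $t\in\Theta$. A vertical segment of length at most $\kappa\mu(\re t)$ joins $t$ to $\partial\Theta$. Along it $|\sin2t|$ and $|\cos^2t|$ change by less than a factor $2$, so its image ends outside $\Omega$. Hence
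$$d_n\leq2\kappa\e|\sin2t|=4\kappa\e|u_n|^{1/2}|1-u_n|^{1/2}\leq8\kappa\e|x_n|\xi_n.$$
Together with \eqref{eq:koebe} this gives $|2x_nP'(u_n)|\geq\frac52\lambda\xi_{n+1}/\xi_n$ for $1\leq n<m$.

The linearized equations are
$$P'(u_n)\dot u_n=\dot x_{n+1}-b\dot x_n-\dot P(u_n),\qquad2x_n\dot x_n=\dot u_n-\beta\dot u_{n-1}-\dot\tau.$$
Use the first to eliminate $\dot u_0,\dots,\dot u_{m-1}$ from the second. By the estimates above the coefficient of $\dot x_n$ becomes $2x_n(1+o(1))$. With $X_0=|\dot x_0|$ and $X_n=|\dot x_n|/\xi_n$ we obtain
\begin{align*}
X_n&\leq(2\lambda)^{-1}X_{n+1}+\beta^{1/3}X_{n-1}+\beta^{-3/4}w\qquad(1\leq n<m),\\
X_m&\leq\beta^{-3/4}|\dot u_m|+\beta^{1/3}X_{m-1}+\beta^{-3/4}w.
\end{align*}
The numbers $2\beta^{1/3}X_0+2\beta^{-3/4}(\lambda^{n-m}|\dot u_m|+w)$, $1\leq n\leq m$, satisfy the reverse inequalities. Since $(2\lambda)^{-1}+\beta^{1/3}<1$, they bound the $X_n$. This proves the second assertion. Finally \eqref{eq:koebe} gives $|\dot u_0|\leq40\e^{-2}|u_0|(2X_1+bX_0+w)$, which implies \eqref{eq:linear}.
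\end{proof}

\subsection{Branches}

The compact set
$$\Omega^\#=(\overline{U_4}\setminus U_3)\cup\phi^{-1}(\cos A)$$
lies in $\Omega\setminus(B^+\cup B^-)$. Fix $\delta_0\in(0,\beta^2)$ such that its closed $3\delta_0$-neighborhood does too. We call a segment {\it regular} if $|x_0^2-u_0|\leq3\beta$ and $u_m\in\Omega^\#$.

\begin{dfn}
A {\it branch} of length $m$ with center $(x_*,e_*)$ is a holomorphic family of segments of length $m$ parametrized by
$$(x_0,u_m,\tau,P)=(x,e,\tau,P)\in D(x_*,3\beta^{1/3})\times D(e_*,3\delta_0)\times\cP.$$
We denote it by the function $g(x,e,\tau,P)=u_0$.
\end{dfn}

By Proposition~\ref{prp:linear}, all coordinates of a branch are $C$-Lipschitz, and
\begin{equation}
\label{eq:branch}
|\partial_xg|\leq\e|g|,\qquad|\partial_\tau g|\leq\beta^{-4/5}|g|,\qquad|\partial_eg|\leq C\lambda^{-m}.
\end{equation}
This includes the case $m=0$, where $g=e$.

\begin{prp}
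\label{prp:branches}
For each $m$ there is a family of at most $C\lambda^{1.01m}$ branches of length $m$ with the following property. Every regular segment of length $m$ lies on one of them, with $|x_0-x_*|<\beta^{1/3}$ and $|u_m-e_*|<\delta_0$. If $|x_0|\leq\beta$, we may take $x_*=0$, and then $|g|\leq5\beta$.
\end{prp}

\begin{proof}
Take $x_*$ from a finite $\beta^{1/3}$-net of $\{|x|\leq2\}$ containing $0$, and $e_*$ from a finite $\delta_0$-net of $\Omega^\#$. We may assume $m\geq1$. By \eqref{eq:linear}, $(x_0,u_m,\tau,P)$ are local coordinates on the set of segments. Continue a given regular segment along straight lines in the domain of the branch. All derivatives stay bounded. By \eqref{eq:linear}, $\log u_0$ changes by $O(\beta^{1/3})$, so $|x_0^2-u_0|$ remains $O(\beta^{1/3})$. By Lemma~\ref{lmm:segment}, $u_n$ remains in $U_2$ for $n<m$. Thus the continuation never leaves the set of segments, and it defines a branch. The bound on $|g|$ also follows.

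A branch is determined by its segment at $(x_*,e_*,0,\phi)$. This segment gives a solution $(u_0,\dots,u_{m-1},x_1,\dots,x_m)\in U_3^m\times E_2^m$ of
$$\phi(u_{n-1})=s(x_n-bx_{n-1}),\qquad x_n^2=s(u_n-\beta u_{n-1})\qquad(1\leq n\leq m)$$
with $s=1$. Let $0\leq s\leq1$, and take a solution in the closure of the domain. By Lemma~\ref{lmm:gate}(i) we have $x_n\in\sqrt s\cos A\subset E_{3/2}$, and then $\phi(u_{n-1})\in E_2$. So there is no solution on the boundary, and the number of solutions with multiplicity is independent of $s$. For $s=0$ it is $(2k)^m\leq\lambda^{1.01m}$.
\end{proof}

From now on only these branches are used. We call $g$ a {\it fold branch} if $x_*=0$ and $|g|\leq5\beta$. For such a branch Cauchy's estimate gives $|\partial_x^2g|\leq1$ on $D(0,\beta^{1/3})$. By \eqref{eq:branch}, $g-x^2$ has exactly one critical point $c_g(e,\tau,P)$ in this disk, and $c_g$ is $C$-Lipschitz. Let $V_g(e,\tau,P)$ be the critical value. Its derivatives are those of $g$ at $c_g$. So $V_g$ is $C$-Lipschitz and
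\begin{equation}
\label{eq:V}
|\partial_\tau V_g|\leq1/2,\qquad|\partial_eV_g|\leq C\lambda^{-m}.
\end{equation}

The {\it angle} of a regular segment is $\vartheta=|2x_0-\partial_xg|$. It measures the transversality between the parabola $u=x^2+\mathrm{const}$ through $(x_0,u_0)$ and the curve on which $u_m$ is constant.

\begin{lmm}
\label{lmm:angle}
A regular segment with angle $\vartheta\leq\beta$ lies on a fold branch $g$, and
$$|x_0-c_g|\leq\vartheta,\qquad|u_0-x_0^2-V_g|\leq2\vartheta^2.$$
\end{lmm}

\begin{proof}
By \eqref{eq:branch}, $2|x_0|\leq\beta+\e(|x_0|^2+3\beta)$, so $|x_0|\leq\beta$. Now use Proposition~\ref{prp:branches} and $|\partial_x^2g|\leq1$.
\end{proof}

\section{Crossings and continua for figure-eight systems}
\label{sec:cross}

This section proves Theorem~\ref{thm:continuum}. We show that a path which cuts across the figure eight, and has a suitable past, contains a subpath whose image does the same.

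Let $\cN$ be the compact set of $(t,y)\in A\times\{|y|\leq2\}$ such that
$$\dist(y,Y^\pm)\leq\beta^{1/5}/2\quad\text{whenever}\quad|t\mp\pi/2|<\beta^{1/3}.$$
Its {\it top} and {\it bottom} are the subsets where $H(t)=\e/4$ and $H(t)=-\e/4$. A {\it crossing} is a path in $\cN$ from the bottom to the top. On $\cN$ we use the functions
$$x=\cos t,\qquad v=\beta y+\tau,\qquad u=x^2+v,\qquad\Pi=(x,u).$$
If $|t\mp\pi/2|<\beta^{1/3}$, then $v\in B^\pm$. At all other points $|u|>4\beta$, and $u=\cos^2\hat t$ for a unique $\hat t$ within $\beta^{1/2}$ of $t$.

\begin{proof}[Proof of Theorem~\ref{thm:continuum}]
Cover $\cN$ by the relatively open sets
$$\cN^\pm=\{|\re t\mp\pi/2|<1/2\},\qquad\cN^0=\{|\cos\re t|>2\sqrt\e\}.$$
On $\cN^\pm$ we have $|u|<1/2$, so $\re\zeta(u)\neq0$ whenever $u\in\Omega$. On $\cN^0$ put $\sigma=\sgn\re x$. If $u\in\Omega$ at a point of $\cN^0$, then $\hat t\in\Theta$ for $\sigma=1$ and $\pi-\hat t\in\Theta$ for $\sigma=-1$, and Lemma~\ref{lmm:riemann}(i) applies.

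\medskip
\noindent{\bf Step I:} {\it The two sides.}

Let $\cM$ be the set $\{u\in U_2\}$ with the points of $\cN^\pm$ at which $\pm\re\zeta(u)<0$ removed. The removed points belong to the other strand of the figure eight, and none of them lies in $\cN^0$. So $\cM$ is open and closed in $\{u\in U_2\}$. On $\cM$ we have $\hat t\in\Theta\cup(\pi-\Theta)$ wherever $\hat t$ is defined. Hence $\cM$ misses the top and the bottom.

Let $\Sigma^\pm$ be the union of $B^\pm$ and the $\zeta$-preimage of the real interval from $0$ to $\Delta^\pm$. It is a continuum which joins $B^\pm$ to a point near $1$. Define a closed subset $Z$ of $\cN$ by the condition $u\in\Sigma^\pm$ on $\cN^\pm$, and by $u\in\zeta^{-1}(\RR)$ on $\cN^0$. These conditions agree on overlaps, and $Z\subset\cM$. We construct a locally constant function $\nu:\cN\setminus Z\to\{\pm1\}$, equal to $1$ on the top and $-1$ on the bottom, such that
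\begin{equation}
\label{eq:side}
\nu=\sigma\sgn\im\zeta(u)\qquad\text{on }(\cN^0\cap\cM)\setminus Z.
\end{equation}

In $\cN^0$, Lemma~\ref{lmm:riemann}(i) shows that each vertical segment of $A$, with $y$ fixed, meets $Z$ exactly once. Put $\nu=1$ above this point and $\nu=-1$ below it. Then \eqref{eq:side} holds.

In $\cN^+$ fix $v_0\in B^+$ and a branch of $\sqrt{u-v_0}$ on $\{|u|<1/2\}\setminus\Sigma^+$. Take the branch of $\sqrt{(u-v)/(u-v_0)}$ which equals $1$ at $u=\infty$. It is defined for $|u|>4\beta$ in all cases, and for all $u\notin B^+$ when $v\in B^+$. By the definition of $\cN$ it is therefore continuous on $\cN^+\setminus Z$. Put
$$\nu=\frac{x}{\sqrt{u-v_0}\,\sqrt{(u-v)/(u-v_0)}}.$$
Then $\nu^2=1$. The top of $\cN^+$ is connected, so we may assume that $\nu=1$ there. The involution $t\mapsto\pi-t$ preserves $u$ and $v$ and reverses $x$ and $H$, so $\nu=-1$ on the bottom. Moving along vertical segments shows that the two definitions agree on $\cN^+\cap\cN^0$. The set $\cN^-$ is treated in the same way.

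\medskip
\noindent{\bf Step II:} {\it Lifting the map.}

On $\cM$ write $\phi(u)=\cos t'$, with $t'\in\CC/2\pi\ZZ$ determined up to sign. Let $\chi$ be the truncation to $[-\e/2,\e/2]$ of
$$\nu\,|\im t'|-\mu(\re t').$$
At a point of $Z$ either $\im t'=0$ or \eqref{eq:B} applies. In both cases the two values of $\nu$ give the same value of $\chi$, so $\chi$ is continuous on $\cM$. At the boundary of $\cM$ we have $|\im t'|=2\e$. Hence $\chi$ extends continuously to $\cN$ by the value $\nu\e/2$ outside $\cM$.

On $\{|\chi|<\e/2\}$ choose the sign of $t'$ so that $\im t'=\nu|\im t'|$. Then $H(t')=\chi$, and $t'$ is continuous wherever $\im t'\neq0$. If $\im t'=0$, then $|\mu(\re t')|<\e/2$, so $|\phi(u)|<\e$. On the open set where $|\phi(u)|<\e$, the value $\zeta(u)$ is close to some $a_j$ and the point lies in $\cN^0$. There $\im\phi(u)=-\sin(\re t')\sinh(\im t')$ has the sign of $T'(a_j)\im\zeta(u)$. By \eqref{eq:side} our choice means that $\sin(\re t')$ has the sign of $-\sigma T'(a_j)$. In other words, on this open set
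\begin{equation}
\label{eq:strand}
t'\text{ is close to }\pm\pi/2\quad\Longleftrightarrow\quad y_{j,\sigma}\in Y^\pm.
\end{equation}
This rule extends $t'$ continuously to all of $\{|\chi|<\e/2\}$.

On the same set we can now write $P(u)+bx=\cos t''$, where $t''=t'+O(b/\e)$ is continuous. Put
$$\cN'=\{|\chi|\leq\e/3,\ |H(t'')|\leq\e/4\},\qquad F(t,y)=(t'',u).$$
Then $\Pi\circ F=f\circ\Pi$. If $|t''\mp\pi/2|<\beta^{1/3}$, then Lemma~\ref{lmm:gate}(ii) and \eqref{eq:strand} give $\dist(u,Y^\pm)=O(\beta^{1/4})$. Thus $F(\cN')\subset\cN$.

\medskip
\noindent{\bf Step III:} {\it Iteration.}

Along a crossing $\chi$ runs from $-\e/2$ to $\e/2$. Since $H(t'')=\chi+o(\e)$, the crossing has a subpath in $\cN'$ whose image under $F$ is a crossing. By induction and compactness, every crossing meets the compact set of points whose forward $F$-orbit stays in $\cN'$.

Apply this to the rectangle $\{t\in A:1/4\leq\re t\leq1/2\}\times\{0\}$. A compact subset of a rectangle which meets every path from the bottom to the top contains a continuum joining the two vertical sides. Its image under $\Pi$ is the required continuum.
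\end{proof}

\section{Polynomial completions}
\label{sec:poly}

From now on $\e$ is fixed. In this section we approximate $\phi$ by polynomials whose behavior outside $U_3$ is under control.

\begin{lmm}
\label{lmm:lemniscate}
There are polynomials $\phi_0$, $\omega$, $q$, a neighborhood $W\subset U_4$ of $\partial U_3$, and $c>0$ such that
\begin{enumerate}
\item $\|\phi_0-\phi\|<\beta^2/2$;
\item $|\omega|\geq c$ and $|\phi_0-\omega-x|\leq(1-c)|\omega|$ on $W$, for all $x\in E_2$;
\item $|q|<1$ on $\overline{U_3}$, $|q|>1+c$ outside $U_3\cup W$, and $q'\neq0$ on $L=\{|q|=1\}$.
\end{enumerate}
\end{lmm}

\begin{proof}
Let $\psi$ be a conformal map of the unit disk onto $E_3$, and define $\mathbf n$ near $\overline{E_3}$ by $\mathbf n(\psi(z))=z\psi'(z)$. On $\partial E_3$ this is an outward normal. By convexity $\re((z-x)\overline{\mathbf n(z)})>0$ for $z\in\partial E_3$ and $x\in\overline{E_2}$. Hence $|z-M\mathbf n(z)-x|<M|\mathbf n(z)|$ for a large constant $M$. Approximate $\phi$ and $M\mathbf n\circ\phi$ on $\overline{U_3}$ by polynomials $\phi_0$ and $\omega$, and take $W$ small. This gives (i) and (ii).

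Hilbert's lemniscate theorem~\cite{R} says that for a compact set with connected complement, and any neighborhood of it, some polynomial has modulus less than $1$ on the set and greater than $1$ outside the neighborhood. Multiplying such a polynomial by a suitable constant close to $1$ gives (iii).
\end{proof}

We fix these objects, and allow $C$ to depend on them. Let $N$ be a large integer and put
$$r=N^{-1/20}.$$
The symbol $o$ now refers to $N\to\infty$. Constants do not depend on $N$ or on the set $\cD$ below.

\begin{prp}
\label{prp:poly}
For large $N$ and any $\cD\subset L$ with $\#\cD\leq r^{-1/20}$ there is a polynomial $P$ with the following properties.
\begin{enumerate}
\item $\|P-\phi_0\|\leq N^{-2}$, and $|P(u)|\geq10(1+|u|)$ outside $U_4$.
\item $P^{-1}(E_2)\setminus U_3$ has at most $CN$ components, called {\it islands}. Each is mapped conformally onto $E_2$ and lies within $C\log N/N$ of $L$, and $|P'|\geq N/C$ on it.
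\item $|P'|\geq N^2$ on every island which meets the $2r$-neighborhood of $\cD$.
\end{enumerate}
\end{prp}

Since $E_2$ is convex, $P^{-1}$ is $C/N$-Lipschitz from $E_2$ to each island. We call an island {\it small} if $|P'|\geq N^2$ on it. Its diameter is then at most $CN^{-2}$.

\begin{proof}
Let $p=\lceil r^{-3/4}\rceil$ and $\Phi(z)=1+2\sum_{j=1}^{p-1}(1-j/p)z^j$. On the unit circle $\re\Phi$ is the Fej\'er kernel. So $\re\Phi\geq0$ on the closed disk, and $\Phi(1)=p$. Put
$$\gamma(z)=r^{1/4}\sum_{y\in\cD}\Phi(z/q(y)),\qquad G=(1+\gamma)^{50},\qquad R=1+\frac{10\log N}{N}.$$
We have $|G(z)|\leq N^2\max\{1,|z|\}^{50p}$. On $\{|z|\leq R\}$ we have $|\gamma'|\leq r^{-2}$, hence $\re\gamma\geq-o(1)$, and hence
\begin{equation}
\label{eq:G}
|G|\geq1-o(1),\qquad|G'|\leq Cr^{-2}|G|.
\end{equation}
For $|z|<1$ we have $|\gamma(z)|\leq2N^{-1/100}/(1-|z|)$.

Let $G_0$ be the Taylor polynomial of $G$ at $0$ of degree $\lfloor C_1\log N\rfloor$. Put $\rho_0=\max_{\overline{U_3}}|q|<1$. By Cauchy's estimates on $|z|=\sqrt{\rho_0}$, we can fix $C_1$ so that $|G-G_0|\leq N^{-3}$ on $\{|z|\leq\rho_0\}$. Cauchy's estimates on $|z|=e^{-1/(200C_1)}$ show that every coefficient of $G_0-1$ has modulus at most $CN^{-1/200}$. Thus $G_0-1$ and $G_0'$ are $o(1)$ on $\{|z|\leq R\}$. Define
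$$P=\phi_0+\omega\cdot(G-G_0)\circ q+q^N.$$
The first half of (i) is clear. Where $|q|\geq R$ we have $|q|^N\geq N^4|q|^{N/2}$, so the last term dominates and $|P(u)|\geq10(1+|u|)$. This region contains the complement of $U_3\cup W$, which proves (i).

Let $u\notin U_3$ and $P(u)\in E_2$. Then $|q(u)|<R$ and $u\in W$. In the identity
$$-q^N=\omega\,G(q)+(\phi_0-\omega-P)+\omega\,(1-G_0(q))$$
the first term on the right dominates, by Lemma~\ref{lmm:lemniscate}(ii) and \eqref{eq:G}. So $|q|^N$ is comparable to $|G(q)|$. It follows that $1-C/N\leq|q(u)|<R$. Hence $u$ is within $C\log N/N$ of $L$, and in particular $u\notin\partial U_3$. Differentiating and using \eqref{eq:G} gives
$$|P'(u)|\geq N|q|^{N-1}|q'|-Cr^{-2}|G(q)|\geq N|G(q)|/C.$$
Since $\deg P\leq CN$ and $E_2$ is simply connected, this proves (ii).

An island as in (iii) lies within $3r$ of some $y\in\cD$. On it $\Phi(q/q(y))=(1+o(1))p$, and the other terms of $\gamma(q)$ have total real part at least $-o(1)$. Hence $|G(q)|\geq(r^{-1/2}/2)^{50}=2^{-50}N^{5/4}$, which proves (iii).
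\end{proof}

For such a polynomial and $|\tau|<\beta^2$ we have $(\tau,P)\in\cP$, and $f=f_{\tau,P}$ is an automorphism of $\CC^2$. For $z\in K$ write $f^n(z)=(x_n,u_n)$.

\begin{lmm}
\label{lmm:bounded}
If $z\in K$, then every $u_n$ lies in $\Omega^\#$, and either in $U_3$ or in an island.
\end{lmm}

\begin{proof}
Let $M=\sup|u_n|$. Then $|x_n|^2\leq2M+1$, so $|P(u_n)|\leq2(1+M)$. If $u_n\notin U_4$, Proposition~\ref{prp:poly}(i) gives $1+|u_n|\leq(1+M)/5$. This first forces $M\leq2$, and is then impossible. So every $u_n$ lies in $U_4$. Lemma~\ref{lmm:gate}(i) now gives $P(u_n)\in\cos A$, and also $\phi(u_n)\in\cos A$ if $u_n\in U_3$.
\end{proof}

\section{Exclusion of tangencies}
\label{sec:excl}

Lemma~\ref{lmm:segment} keeps an orbit away from the fold except immediately after a visit to an island. In this section we choose $P$ and $\tau$ so that these remaining passages are transverse.

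For $z\in K$ let $m(z)\in\{0,1,\dots,\infty\}$ be the first time $n\geq0$ at which $u_n$ lies in an island. For finite $m\leq m(z)$ the orbit from time $0$ to time $m$ is a regular segment. Let $\alpha_m$ be its slope $\partial_xg$. If $m\leq m'\leq m(z)$, the variation with $\dot x_0=1$ and $\dot u_{m'}=0$ satisfies $\alpha_{m'}=\alpha_m+\partial_eg\cdot\dot u_m$ and $|\dot u_m|\leq C$. Hence
\begin{equation}
\label{eq:slopes}
|\alpha_{m'}-\alpha_m|\leq C\lambda^{-m}.
\end{equation}
Put $\vartheta(z)=|2x_0-\alpha_{m(z)}|$, using the limit of the slopes if $m(z)=\infty$.

\begin{prp}
\label{prp:transverse}
For large $N$ there are a polynomial $P$ as in Proposition~\ref{prp:poly} and $|\tau|<\beta^2$ such that $\vartheta(z)\geq N^{-9/10}$ for every $z\in K$ whose coordinate $u_{-1}$ lies in an island.
\end{prp}

We first cover all possible futures by a small family of curves which does not depend on $P$.

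\begin{lmm}
\label{lmm:cover}
For small $\rho>0$ there is a family $\cF_\rho$ of at most $C\rho^{-1.01}$ functions $h(x,\tau)=g(x,e,\tau,\phi_0)$, independent of $N$ and $P$, with the following property. Let $z\in K$ and $\rho\geq\max\{N^{-2},\lambda^{-m(z)}\log N/N\}$. Then for some $h\in\cF_\rho$ we have $|x_0-x_*|<\beta^{1/3}$ and
\begin{equation}
\label{eq:cover1}
|u_0-h(x_0,\tau)|\leq C\rho,\qquad|2x_0-\partial_xh(x_0,\tau)|\geq\vartheta(z)-C\rho.
\end{equation}
If $\vartheta(z)\leq\sqrt\rho$, we may take $g$ to be a fold branch, and $V_h(\tau)=V_g(e,\tau,\phi_0)$ satisfies
\begin{equation}
\label{eq:cover2}
|\beta u_{-1}+\tau-V_h(\tau)|\leq C\rho.
\end{equation}
\end{lmm}

\begin{proof}
Let $M$ be the least integer with $\lambda^{-M}\leq\rho$. For each branch of length $M$ take $e=e_*$. For each branch of length $m<M$ let $e$ run through a $\rho\lambda^m$-net of $L\cap D(e_*,2\delta_0)$. Since $L$ has finite length, the number of functions is at most $C\sum_{m\leq M}\lambda^{1.01m}/(\rho\lambda^m)\leq C\rho^{-1.01}$.

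Given $z$, take the branch $g$ through its segment of length $m=\min\{M,m(z)\}$. By Proposition~\ref{prp:poly}(ii), one of the chosen points $e$ satisfies $\lambda^{-m}|u_m-e|\leq C\rho$. So $g(\cdot,u_m,\tau,P)$ is uniformly within $C\rho$ of $h(\cdot,\tau)$. Cauchy's estimate and \eqref{eq:slopes} give \eqref{eq:cover1}. If $\vartheta(z)\leq\sqrt\rho$, the segment has angle at most $2\sqrt\rho\leq\beta$. Since $u_0-x_0^2=\beta u_{-1}+\tau$, Lemma~\ref{lmm:angle} and \eqref{eq:V} give \eqref{eq:cover2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:transverse}]
By \eqref{eq:V}, the map $\tau\mapsto\tau-V_h(\tau)$ shrinks distances by at most a factor $2$. We use this repeatedly.

\medskip
\noindent{\bf Step I:} {\it Choice of the polynomial.}

Let $L_r$ be an $r$-net of $L$ with at most $C/r$ points. Fix a large constant $C_2$. For $|\tau_0|<\beta^2/2$ let $\cD(\tau_0)$ be the set of $y\in L_r$ such that
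$$|\beta y+\tau_0-V_h(\tau_0)|\leq C_2r$$
for some $h\in\cF_r$ coming from a fold branch. For given $y$ and $h$ this inequality holds on a set of area at most $Cr^2$. So the average of $\#\cD(\tau_0)$ is at most $Cr^{-0.01}$. Fix $\tau_0$ with $\#\cD(\tau_0)\leq r^{-1/20}$, and let $P$ be given by Proposition~\ref{prp:poly} for $\cD=\cD(\tau_0)$.

From now on $\tau\in D(\tau_0,r)$. If $u_{-1}$ lies in an island, it is within $2r$ of some $y\in L_r$. If also $\vartheta(z)\leq\sqrt r$, then \eqref{eq:cover2} with $\rho=r$ shows that $y\in\cD$. Therefore
\begin{equation}
\label{eq:small}
\vartheta(z)>\sqrt r\quad\text{if $u_{-1}$ lies in an island which is not small.}
\end{equation}

Call a pair $(\tau,z)$ {\it bad} if $z$ belongs to the set $K$ of $f_{\tau,P}$, the point $u_{-1}$ lies in an island $I$, and $\vartheta(z)<N^{-9/10}$. By \eqref{eq:small}, $I$ is small, so $u_{-1}$ is determined by $I$ up to $CN^{-2}$. The disk $D(\tau_0,r)$ has area $\pi N^{-0.1}$. It suffices to cover the parameters of bad pairs by a set of smaller area.

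\medskip
\noindent{\bf Step II:} {\it Late returns.}

Consider bad pairs with $\lambda^{m(z)}\geq N^{1/4}$. Lemma~\ref{lmm:cover} applies with $\rho=N^{-6/5}$. By \eqref{eq:cover2}, the island $I$ and the function $h$ determine $\tau$ up to $C\rho$. These parameters are thus covered by a set of area at most
$$CN\cdot\rho^{-1.01}\cdot\rho^2=CN^{-0.188}.$$

\medskip
\noindent{\bf Step III:} {\it Early returns.}

Consider bad pairs with $m=m(z)$ and $\lambda^m<N^{1/4}$. To such a pair attach the triple $(I,g,I')$, where $g$ is the fold branch through its segment of length $m$ and $I'$ is the island containing $u_m$. For each $m$ there are at most $CN^2\lambda^{1.01m}$ triples. Let $(\tau,z)$ and $(\tilde\tau,\tilde z)$ have the same triple. Lemma~\ref{lmm:angle} and \eqref{eq:V} give
\begin{equation}
\label{eq:tau}
|\tau-\tilde\tau|\leq C\big(N^{-9/5}+\lambda^{-m}|u_m-\tilde u_m|\big)\leq C/N.
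\end{equation}
Since $c_g$ and the coordinates of the branch are $C$-Lipschitz, Lemma~\ref{lmm:angle} also gives $|x_0-\tilde x_0|\leq CN^{-9/10}$, and then $|x_m-\tilde x_m|\leq CN^{-9/10}$.

We claim that the bad pairs with a given triple fall into at most $CN^{0.505}/r$ classes, within each of which
\begin{equation}
\label{eq:class}
|u_m-\tilde u_m|\leq CN^{-3/2}r^{-1/2}.
\end{equation}
If $I'$ is small, one class suffices. Otherwise $\vartheta(f^{m+1}(z))>\sqrt r$ by \eqref{eq:small}. Let $\tau^*$ and $u^*$ be the values of $\tau$ and $u_m$ for one fixed pair with this triple. Apply \eqref{eq:cover1} to $f^{m+1}(z)$ with $\rho=N^{-1/2}$, and use \eqref{eq:tau}. For some $h\in\cF_\rho$ the function $\Psi(x)=x^2+\beta u^*+\tau^*-h(x,\tau^*)$ satisfies
$$|\Psi(x_{m+1})|\leq CN^{-1/2},\qquad|\Psi'(x_{m+1})|\geq\sqrt r/2.$$
We have $|\Psi''|\leq C$ on $D(x_*,\beta^{1/3})$. Divide this disk into at most $C/r$ convex pieces, on each of which $\Psi'$ varies by at most $\sqrt r/4$. Classify the pairs by $h$ and by the piece containing $x_{m+1}$. Within a class, $x_{m+1}$ varies by at most $CN^{-1/2}r^{-1/2}$. So does $P(u_m)=x_{m+1}-bx_m$. Since $P^{-1}:E_2\to I'$ is $C/N$-Lipschitz, \eqref{eq:class} follows.

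By \eqref{eq:tau}, \eqref{eq:class} and $\lambda^m<N^{1/4}$, the parameters of one class form a set of diameter at most $C\lambda^{-m}N^{-3/2}r^{-1/2}$. The total area needed is at most
$$C\sum_{m\geq0}N^2\lambda^{1.01m}\cdot N^{0.505}r^{-1}\cdot\lambda^{-2m}N^{-3}r^{-1}\leq CN^{-0.395}.$$
This bound and the bound of Step II are both $o(N^{-0.1})$. Hence some $\tau\in D(\tau_0,r)$ belongs to no bad pair.
\end{proof}

\section{Hyperbolicity of the completed systems}
\label{sec:hyp}

We now deduce hyperbolicity from Proposition~\ref{prp:transverse} and prove the results of the introduction. We use the criterion of Yoccoz, in the form given by Bochi and Gourmelon~\cite{BG}: {\it a continuous invertible linear cocycle over a homeomorphism of a compact space has a dominated splitting of index $i$ if and only if the ratio of the $(i+1)$-st to the $i$-th singular value of its $n$-th iterate tends to zero uniformly exponentially.}

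\begin{proof}[Proof of Theorem~\ref{thm:completion}]
Take $N$ large, and take $P$ and $\tau$ from Proposition~\ref{prp:transverse}. Let $z\in K$, and let $(\dot x_n,\dot u_n)$ be the image of $(0,1)$ under $Df^n(z)$. For $n\leq m(z)$, \eqref{eq:branch} and Proposition~\ref{prp:linear} give $|\dot u_n|\geq\lambda^n/C$ and $|\dot x_n|\leq C|\dot u_n|$. So at the first visit to an island
\begin{equation}
\label{eq:cone}
|\dot x_n|\leq N^{19/20}|\dot u_n|.
\end{equation}

Suppose that \eqref{eq:cone} holds at some visit to an island. Shift the indices so that this visit occurs at time $-1$, and write $z$ again for the point at time $0$. Since $|P'(u_{-1})|\geq N/C$, we have $|\dot x_0|\geq N|\dot u_{-1}|/C$. For finite $m\leq m(z)$,
$$\partial_eg\cdot\dot u_m=\dot u_0-\alpha_m\dot x_0=(2x_0-\alpha_m)\dot x_0+\beta\dot u_{-1}.$$
If $m=m(z)$ or $\lambda^m\geq N$, then $|2x_0-\alpha_m|\geq N^{-9/10}/2$ by Proposition~\ref{prp:transverse} and \eqref{eq:slopes}. For these $m$ we get
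$$|\dot u_m|\geq\lambda^mN^{-9/10}|\dot x_0|/C\geq\lambda^{m+1}|\dot u_{-1}|$$
and $|\dot x_m|\leq C(|\dot x_0|+|\dot u_m|)\leq CN^{9/10}|\dot u_m|$. Thus \eqref{eq:cone} holds again at the next visit.

Return to the original indices. By induction $|\dot u_n|\geq\lambda^n/C$ for all $n\geq0$, except possibly during the first $1+\log N/\log\lambda$ steps after a visit. These steps cost a bounded factor, since $Df^{-1}$ is bounded on $K$. Hence there is $c_N>0$ with
$$\|Df^n(z)\|\geq c_N\lambda^n\qquad(z\in K,\ n\geq0).$$
The product of the two complex singular values of $Df^n$ is $(b\beta)^n\leq1$. The criterion above, with real index $2$, gives a dominated splitting over $K$. It is unique, so it consists of two complex line bundles. On the dominating bundle the norm of $Df^n$ is comparable to $\|Df^n\|$. On the other it is comparable to $(b\beta)^n/\|Df^n\|$. So the first is uniformly expanded and the second uniformly contracted.
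\end{proof}

We also use the following results of Bedford and Smillie~\cite{BS1} on a dissipative hyperbolic map. The set $K^-$ has no interior, and the interior of $K^+$ is the union of the basins of the attracting cycles. The set $\partial K^+$ is the union of the stable manifolds of the points of $J$, each an injectively immersed copy of $\CC$. Nearby maps are hyperbolic, and conjugate to the given one on their Julia sets.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\e=a^{1/104}$, and let $f$ be given by Theorem~\ref{thm:completion}. Then $f$ has Jacobian $a$, it is hyperbolic, and all its periodic points are saddles. Hence $K^+$ has no interior and $J=K$.

Let $\mathcal C\subset K^+$ be the continuum of Theorem~\ref{thm:continuum}. Every Hausdorff limit of the sets $f^n(\mathcal C)$ as $n\to\infty$ is a connected subset of $K$. Suppose that all these limits are points. Then the diameter of $f^n(\mathcal C)$ tends to zero, so $\mathcal C$ lies in a single stable manifold $W^s\cong\CC$. The entire function $u-x^2-\tau$ on $W^s$ has uncountably many zeros, so it vanishes identically. By Liouville's theorem $W^s$ is an unbounded subset of the parabola. But distant points of the parabola lie in the region $\{|u|\geq\max\{|x|,M\}\}$, all of whose points escape when $M$ is large. This contradiction shows that $J$ contains a nondegenerate continuum.
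\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:open}]
Let $d$ be the degree of the map just constructed. By~\cite{FM}, $f^n$ has $d^n$ fixed points counted with multiplicity. They are all saddles, so they are distinct and lie in $J$. By structural stability, the Julia set of a nearby map of the same degrees also contains $d^n$ points of period dividing $n$, and a nondegenerate continuum. Such a map therefore has only saddle periodic points and is not conjugate on $J$ to a subshift.

Suppose that it were conjugate to the inverse limit of an expanding polynomial on its Julia set. Counting periodic points shows that the polynomial has degree $d$ and no attracting cycle in $\CC$. Its Julia set is then a Cantor set, so the inverse limit is totally disconnected. This is a contradiction.
\end{proof}

\end{document}
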